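\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\bfe}{\boldsymbol{E}}
\newcommand{\bfh}{\boldsymbol{h}}
\newcommand{\bfy}{\boldsymbol{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
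\newcommand{\Proof}{\noindent\emph{Proof.} }
\newcommand{\CVD}{\hfill$\square$\par\medskip}

\title{Multiplicity estimates and measures of algebraic independence for $t$-motives.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

This article has two goals, and one argument reaches both. The first is a measure of algebraic independence for the periods of an arbitrary Anderson $t$-motive, that is, a quantitative form of the theorem of Papanikolas. The second is a multiplicity estimate for an arbitrary one-parameter family of $t$-motives. In both cases the bound is best possible up to a power of the logarithm of the degree.

We begin with some notation. Let $q$ be a power of a prime $p$. We put $A=\FF_q[\theta]$, $K=\FF_q(\theta)$ and $K_\infty=\FF_q((1/\theta))$, with $|\theta|=q$. Let $C$ be the completion of an algebraic closure of $K_\infty$, and $\Kb$ the algebraic closure of $K$ in $C$. The Tate algebra $\TT\subset C[[t]]$ consists of the series converging for $|t|\le1$, and the {\em twist} $\psi^{(i)}$ of a series is obtained by raising its coefficients to the power $q^i$. For $x\ge1$ we write $\Log x=1+\log x$.

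Periods of $t$-motives are the values at $t=\theta$ of the solutions $\psi\in\TT^r$ of systems
\begin{equation}\label{motive}
\psi=\Phi\psi^{(1)},\qquad \Phi\in\Mat_r(\Kb[t]),\qquad \det\Phi\in\Kb^\times(t-\theta^q)^s,\quad s\ge0.
\end{equation}
This is the equation $\psi^{(-1)}=\Phi^{(-1)}\psi$ of Anderson, Brownawell and Papanikolas, who show that $\psi$ is entire \cite[Proposition 3.1.3]{ABP}. We will call $\Kb(\psi(\theta))$ a {\em field of periods}. When $\psi$ lists the entries of a rigid analytic trivialisation of a $t$-motive, Papanikolas \cite[Theorem 1.1.7]{Pa} proved that the transcendence degree of this field is the dimension of the motivic Galois group. His theorem, the analogue of Grothendieck's period conjecture, does not say how small a non-zero polynomial in the periods can be. Our first result answers this question.

\begin{Theorem}\label{periods}
Let $\xi_1,\ldots,\xi_m$ belong to a field of periods of transcendence degree $n$ over $K$. There is a constant $c>0$ such that, for all integers $D,N\ge1$ and all $P\in A[X_1,\ldots,X_m]$ of total degree $\le D$ in the $X_i$ and of degree $\le N$ in $\theta$, either $P(\xi_1,\ldots,\xi_m)=0$ or
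$$
\log|P(\xi_1,\ldots,\xi_m)|\ge -c\,D^n\bigl(N+D\Log^2D\bigr).
$$
\end{Theorem}

If $n\ge1$ and the $\xi_i$ form a transcendence basis, the box principle shows that the term $D^nN$ cannot be improved (Remark~\ref{sharp}). Thus {\em every such field has transcendence type at most $n+1+\epsilon$ for all $\epsilon>0$}, in the sense of Lang, while a type smaller than $n+1$ is impossible.

Here are two examples. Let $\tilde\pi$ be the Carlitz period and $\zeta$ the Carlitz zeta function. Let $E,g,h$ be Gekeler's functions on $\Omega=C\setminus K_\infty$ (see \cite{Ge}), and put $j=-g^{q+1}/h^{q-1}$.

\begin{Corollary}\label{examples}
The inequality of Theorem~\ref{periods} holds
\begin{enumerate}
\item for $\tilde\pi,\zeta(s_1),\ldots,\zeta(s_d)$, where the $s_i$ are positive integers, with $n=d+1$;
\item for $E(z_0),g(z_0),h(z_0)$, where $z_0\in\Omega$ and $j(z_0)\in\Kb$, with $n=2$.
\end{enumerate}
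\end{Corollary}

By Chang and Yu \cite{CY}, the first exponent is optimal when the $s_i$ are distinct and divisible neither by $p$ nor by $q-1$.

As far as we know, measures of algebraic independence in positive characteristic were available only in special cases, through work of Becker \cite{Be} and Denis on Mahler's method; see the survey \cite{Fe}. For $n$ algebraically independent values of complex Mahler functions, the measure of Becker and Nishioka has the shape $D^n(N+D^{n+2})$, where $N$ is the logarithmic height \cite[Chapter 4]{Ni2}. Later results for these functions are in \cite{Zo2,AF}.

The proof of Theorem~\ref{periods} grew out of another problem. Bosser and Pellarin conjectured that a non-zero Drinfeld quasi-modular form $f$ of weight $w$ and depth $l\ge1$ vanishes at infinity to an order $\nu_\infty(f)\le c(q)\,l(w-l)$; see \cite[Conjecture 1.1]{BP}. Pellarin \cite{Pe} proved this for $w\ge c'(q)\,l^{5/2}$, by means of deformations attached to the family of $t$-motives of the Drinfeld modules of rank two. In \cite[Theorem 1.2]{BP} the bound is stated for all $w$, with an extra factor $\Log(w-l)$ (\footnote{We do not use this statement, whose proof in the arXiv version has a gap. The sum in Lemma 3.3 of \cite{BP} should be restricted to $s\le\nu$. For the value $\nu=1$ chosen there, Lemma 3.4 would contradict Lemma 3.2.}). These arguments end with a resultant in one variable. We will treat all families, of any rank.

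Let $\OO$ be the local ring of a smooth algebraic curve over $C$ at a closed point, with uniformiser $z$, so that $\OO\subset C[[z]]$. A family of $t$-motives is described near this point by a matrix $\Phi\in\Mat_r(\OO[t])$ with $\det\Phi\in\OO^\times(t-\theta^q)^s$. Let $\Phi_0$ be its value at $z=0$. Extending the twist by $z^{(1)}=z^q$, there is a unique matrix
\begin{equation}\label{family}
\bfy\in 1+z\Mat_r(C(t)[[z]])\quad\text{such that}\quad \bfy\Phi_0=\Phi\bfy^{(1)},
\end{equation}
and its coefficients are regular at $t=\theta$ (Section~\ref{applications}). We put $Y=\bfy|_{t=\theta}$. If $\Psi(z)$ is a rigid analytic trivialisation depending analytically on $z$, then $\bfy=\Psi(z)\Psi(0)^{-1}$, so $Y$ is the normalised period matrix of the family.

\begin{Theorem}\label{multiplicity}
Let $n$ be the transcendence degree over $C(z)$ of the entries of $Y$. There is a constant $c>0$ such that, for all integers $D,N\ge1$ and every polynomial $P$ over $C$ of degree $\le N$ in $z$ and of total degree $\le D$ in $r^2$ further variables, either $P(z,Y)=0$ or
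$$
\ord_{z=0}P(z,Y)\le c\,D^n\bigl(N+D\Log D\bigr).
$$
\end{Theorem}

This is a counterpart, in characteristic $p$, of Nesterenko's multiplicity estimate for linear differential systems (see \cite{NP}). The complete statement, Theorem~\ref{main}, also allows singular points. At the cusp of the Drinfeld modular curve it gives the following bound, which implies the inequality stated in \cite{BP} with another constant.

\begin{Corollary}\label{quasi}
A non-zero Drinfeld quasi-modular form $f$ of weight $w$ and depth $l\ge1$ satisfies $\nu_\infty(f)\le c(q)\,l\,(w-l+l\log l)$.
\end{Corollary}

Let us describe the method. Both theorems bound the valuation, at a place of a function field in one variable, of a polynomial in the solutions of a twisted equation specialised at $t=\theta$. They differ according to whether $\theta$ is a constant of that field. Section~\ref{preliminaries} sets up this common framework. The idea of regarding a period as the value of a Mahler function goes back to Denis \cite{De}.

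Section~\ref{criterionsection} contains a criterion modelled on those of Philippon (see \cite{NP}), for which we give a short proof by Samuel multiplicities. From it we deduce a multiplicity estimate {\em before} specialisation. This is a semilinear version of a theorem of Nishioka \cite{Ni1}; see also \cite{Zo1}.

The main difficulty, treated in Section~\ref{theproof}, is the specialisation. We take from \cite{Pe} the construction of an auxiliary function, and the observation that the degree in $t$ of its leading coefficient is about $D\Log D$. Pellarin protects this coefficient from specialisation by twisting many times, which {\em multiplies} the size of the function by about $D\Log D$. We apply instead a hyperderivative which moves $\theta$ and fixes $t$. This keeps the degree $D$ unchanged and only {\em adds} $O(D\Log^2D)$ to the size, which is why the exponents come out optimal. That a Frobenius structure gives rise to hyperderivatives is classical (see \cite{MP}), and hyperderivatives in $\theta$ appear in transcendence theory in \cite{BD,De}. Combining derivatives of an auxiliary function with a zero estimate and a criterion is the scheme of Nesterenko and Philippon \cite{NP,Ph}.

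The statements of this introduction are deduced in Section~\ref{applications}.

\section{Preliminaries}\label{preliminaries}

Until the end of Section~\ref{theproof} we fix a field $k\supset\FF_q$, a finite extension $L$ of $k(z)$ contained in $k((z))$, and an element $\theta\in L$ transcendental over $\FF_q$. We speak of the {\em geometric case} if $\theta\in k$, and of the {\em arithmetic case} otherwise. In the arithmetic case $\theta$ is transcendental over $k$, because $k$ is algebraically closed in $k((z))$.

\subsection{Formal series and their specialisation.}

Let $v$ be the $z$-adic valuation of $k(t)((z))$. The coefficient of $z^m$ in a series, vector or matrix $F$ is written $[F]_m$. The twist of an element of $k(t)$ is obtained by raising its coefficients to the power $q$, and we set
$$F^{(1)}=\sum_m[F]_m^{(1)}z^{qm}.$$
This is a field endomorphism of $k(t)((z))$ which fixes $t$ and induces $x\mapsto x^q$ on $k((z))$.

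Let $\RR$ be the set of $F\in k(t)((z))$ such that no coefficient $[F]_m$ has a pole at $\theta$ and the series
$$F(\theta):=\sum_m[F]_m(\theta)\,z^m$$
converges in $k((z))$. The first condition is automatic in the arithmetic case, and the second in the geometric case. The set $\RR$ is a ring containing $k((z))[t]$, and $F\mapsto F(\theta)$ is a homomorphism of $k((z))$-algebras.

The {\em size} of $b\in k[t,z^{\pm1}]$ is the largest value of $i+|j|$ over the monomials $t^iz^j$ occurring in $b$, with $\size(0)=0$. For a matrix or a polynomial with coefficients in $k[t,z^{\pm1}]$ we take the largest size of a coefficient. We have $\size(bb')\le\size(b)+\size(b')$ and $\size(b^{(1)})\le q\size(b)$. The degree of the polar divisor of $b(\theta)\in L$ is at most a constant times $\size(b)$. Hence there is $c_0\ge1$ such that
\begin{equation}\label{liouville}
|v(b(\theta))|\le c_0\size(b)\qquad\text{whenever } b(\theta)\ne0.
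\end{equation}
For $b\in k(t)$, we let $\hgt(b)$ be the larger of the degrees of its numerator and denominator in lowest terms, with $\hgt(0)=0$.

A {\em form} is a homogeneous polynomial in $X=(X_1,\ldots,X_r)$, and its degree is its degree in $X$. If $Q$ is a form with coefficients in $L[t]$, then $Q_\theta$ is obtained by setting $t=\theta$.

Finally, let $k'$ be a field and $x\in k'((z))^r$ a non-zero vector. We denote by $n(x)$ the transcendence degree over $k'(z)$ of the field generated by the quotients $x_i/x_j$ with $x_j\ne0$. This will be used for $k'=k$ and for $k'=k(t)$.

\subsection{Admissible vectors.}

\begin{Definition}
{\em A non-zero vector $\ff\in k(t)((z))^r$ is {\em admissible} if its coefficients have no pole at $\theta$, and if there are $\rho\in k[t]$ and $\Phi\in\Mat_r(L[t])$ such that
\begin{equation}\label{system}
\rho\ff=\Phi\ff^{(1)},\qquad (\rho\det\Phi)^{(i)}(\theta)\ne0\quad\text{for all } i\ge0.
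\end{equation}
We put $\kappa=1$ if $\det\Phi$ is the product of an element of $L^\times$ and an element of $k[t]$, and $\kappa=2$ otherwise.}
\end{Definition}

The constants $c_1,c_2,\ldots$, and those implied by $\ll$ and $O(\cdot)$, depend only on $k,L,\theta,\ff,\rho,\Phi$, unless otherwise stated. The next lemma extends a property of the deformations studied in \cite{Pe}.

\begin{Lemma}\label{coefficients}
Let $\ff$ be admissible. For every integer $M\ge1$ there is a non-zero $d_M\in k[t]$ such that $d_M$ and the entries of $d_M[\ff]_m$, $m<M$, are polynomials of degree $\ll\Log M$. Moreover, $\ff\in\RR^r$.
\end{Lemma}

\Proof Choose $a\ge0$ such that $[\Phi]_i=0$ for $i<-a$. The entries of the $[\Phi]_i$ are polynomials in $t$ of bounded degree, and
\begin{equation}\label{recursion}
\rho\,[\ff]_m=\sum_{i+qj=m}[\Phi]_i\,[\ff]_j^{(1)}.
\end{equation}
If $m<a+q^{s+1}$, only indices $j<a+q^s$ contribute. So if $d$ is a common denominator for the indices below $a+q^s$, then $\rho\,d^{(1)}$ is one for the indices below $a+q^{s+1}$, and the degrees of the denominator and numerators increase by $O(1)$. For $s=0$ only finitely many non-zero coefficients are involved. The first assertion follows by induction. In the arithmetic case, (\ref{liouville}) then shows that the entries of $[\ff]_m(\theta)z^m$ have valuation at least $m-O(\Log m)$ for $m\ge1$. This gives the second assertion. \CVD

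We can now state the general result.

\begin{Theorem}\label{main}
Let $\ff$ be admissible, and suppose that $\omega=\ff(\theta)$ is non-zero. Then $n(\omega)=n(\ff)$; call this number $n$. For all integers $D,N\ge1$ and every form $Q\in k[t,z][X]$ of degree $D$ and size $\le N$ such that $Q_\theta(\omega)\ne0$, we have
$$
v(Q_\theta(\omega))\ll D^n\bigl(N+D\Log^\kappa D\bigr).
$$
\end{Theorem}

\subsection{A normalisation.}

\begin{Lemma}\label{reduction}
It is enough to prove Theorem~\ref{main} when the following conditions hold.
\begin{enumerate}
\item The entries of $\Phi$ lie in $k[t,z^{\pm1}]$.
\item We have $\min_i v(\ff_i)=0$.
\item There is $\Theta\in\Mat_r(k(z))$ with $\theta\omega=\Theta\omega$.
\end{enumerate}
\end{Lemma}

\Proof Let $\beta$ be a basis of $L$ over $k(z)$, written as a column. The extension $k((z))/k(z)$ is separable, so $\beta^{(1)}$ is again a basis, and $\beta=B\beta^{(1)}$ with $B$ invertible over $k(z)$. For $x\in L[t]$ define a matrix $M(x)$ over $k(z)[t]$ by $x\beta=M(x)\beta$. The vector $\ff'=\ff\otimes\beta$, with blocks $\ff_i\beta$, satisfies $\rho\ff'=\Phi'\ff'^{(1)}$, where $\Phi'$ has blocks $M(\Phi_{ij})B$. Its coefficients have no pole at $\theta$, and
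$$\delta':=\det\Phi'=(\det B)^r\,{\rm Norm}_{L(t)/k(t,z)}(\det\Phi).$$

In the geometric case the norm commutes with twisting and with evaluation at $\theta$, so $\ff'$ is admissible. In the arithmetic case, $\delta'^{(i)}(\theta)=\delta'(\theta^{1/q^i})^{q^i}$ is non-zero for all $i\ge i_0$, say, because the $\theta^{1/q^i}$ are distinct. We then replace $\ff',\rho,\Phi'$ by their $i_0$-th twists, and obtain the admissible vector $\ff^{(i_0)}\otimes\beta^{(i_0)}$. Here $\ff^{(i_0)}$ is admissible too, and by (\ref{system}) its value at $\theta$ is the image of $\omega$ under an invertible matrix over $L$.

Choose a non-zero $a\in k[z]$ such that $a\Phi'$ has entries in $k[t,z]$. Put $\ff''=z^b\ff'/a$, with the integer $b$ chosen so that condition 2 holds. The matrix becomes $(az^{-b})^{q-1}\Phi'$, which satisfies condition 1. None of these steps increases $\kappa$.

The entries of $\omega''=\ff''(\theta)$ span $\sum_iL\omega_i$ over $k(z)$. This gives condition 3 and $n(\omega'')=n(\omega)$. In the same way $n(\ff'')=n(\ff)$. Finally $e\,\omega=\Lambda\omega''$ for a non-zero $e\in k[z]$ and a matrix $\Lambda$ over $k[z]$. The form $Q(\Lambda X)$ has degree $D$ and size at most $N+O(D)$, and its value at $t=\theta$, $X=\omega''$ is $e^DQ_\theta(\omega)$. So the theorem for $\ff''$ implies the theorem for $\ff$. \CVD

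{\em We assume these three conditions in Sections \ref{criterionsection} and \ref{theproof}}, and we write $\delta=\det\Phi$. Condition 3 allows us to eliminate $\theta$ from the coefficients of a form.

\begin{Lemma}\label{eliminate}
Let $Q\in k[t,z^{\pm1}][X]$ be a form of degree $D\ge1$ and size $\le N$, where $N\ge1$ is an integer. There are a form $R\in k[z][X]$ of degree $D$ and a non-zero $\eta\in k[z]$ such that $R(\omega)=\eta\,Q_\theta(\omega)$, $\deg_zR\ll N$ and $\deg\eta\ll N$.
\end{Lemma}

\Proof In each monomial of $Q$, collect the power $t^a$ of $t$ with one factor $X_i$, and replace $t^aX_i$ by the $i$-th entry of $\Theta^aX$. Then multiply by $\eta=(ze)^N$, where $e\in k[z]$ is a common denominator of the entries of $\Theta$. \CVD

\section{A criterion and the estimate for generic $t$}\label{criterionsection}

\subsection{The criterion.}

Let $k'$ be any field and $x\in k'((z))^r$ a non-zero vector. For a form $P\in k'[z][X]$ we put
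$$v_x(P)=v(P(x))-\deg(P)\min_iv(x_i).$$
We say that $P$ has {\em bidegree} $\le(H,D)$ if $\deg_zP\le H$ and $\deg P\le D$.

\begin{Proposition}\label{criterion}
Let $\sigma\ge2$, $U\ge1$ and $H\ge D\ge1$ be integers, and put $n=n(x)$. Suppose that for every integer $S$ with $1\le S<U$ there is a form $P$ of bidegree $\le(H,D)$ such that
\begin{equation}\label{chain}
S<v_x(P)\le\sigma S.
\end{equation}
Then the following hold, with constants depending only on $x$ and $\sigma$.
\begin{enumerate}
\item We have $U\ll HD^n$.
\item If a form $Q$ of bidegree $\le(H',D')$ satisfies $U\le v_x(Q)<\infty$, then $U\ll D^n(H'+D'H/D)$.
\end{enumerate}
\end{Proposition}

\Proof We may suppose that $v(x_1)$ is minimal. Setting $X_1=1$, we regard forms as elements of $B=k'[z,X_2,\ldots,X_r]$, the coordinate ring of an affine chart $\Aff^r$ of $\PP^1\times\PP^{r-1}$. Let $\phi:B\to k'[[z]]$ be the homomorphism of $k'[z]$-algebras sending $X_i$ to $x_i/x_1$, so that $v_x(P)=v(\phi(P))$. The ideal $\ker\phi$ defines an integral subvariety $W$ of dimension $n+1$.

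For $S\ge1$ put $I_S=\phi^{-1}(z^Sk'[[z]])$. Then $B/I_S\simeq k'[z]/(z^S)$, and $I_1$ is the maximal ideal of a rational point $o$. We have
\begin{equation}\label{ideals}
I_S^{\sigma}\subset I_{\sigma S},\qquad I_S+(P)=I_{\min\{S,v_x(P)\}}\quad(P\in I_1).
\end{equation}

\emph{Multiplicities and degrees.} Let $Z\subset\Aff^r$ be a closed integral subvariety of dimension $d$. Let $e_S(Z)$ be the Samuel multiplicity of $I_S$ in the local ring $\OO_{Z,o}$, with $e_S(Z)=0$ if $o\notin Z$. It is non-decreasing in $S$. Let $\alpha,\beta$ be the hyperplane classes of the two factors of $\PP^1\times\PP^{r-1}$, and put
$$\deg Z=(H\alpha+D\beta)^d\cdot\overline Z\ \ge1.$$
Both functions extend linearly to cycles. If $d\ge1$ and $P\in B$ does not vanish identically on $Z$, let $Z\cdot P$ be the divisor of $P$ on $Z$. A polynomial $P$ of bidegree $\le(H',D')$ defines a section of $\OO(H',D')$, whose divisor on $\overline Z$ is effective. Hence
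\begin{equation}\label{bezout}
\deg(Z\cdot P)\le(H'\alpha+D'\beta)(H\alpha+D\beta)^{d-1}\cdot\overline Z.
\end{equation}
We also have
\begin{equation}\label{cut}
e_S(Z)\le e_S(Z\cdot P)\qquad\text{if }P\in I_S.
\end{equation}
To see this, suppose $o\in Z$ and write $R=\OO_{Z,o}$, $I=I_SR$. Multiplication by $P$ maps $R/I^{m-1}$ to $R/I^m$, with cokernel $R/(I^m,P)$. Therefore
$$\length R/(I^m,P)\ge\length R/I^m-\length R/I^{m-1}.$$
Letting $m$ tend to infinity, we find that the multiplicity of $I$ in $R/(P)$ is at least $e_S(Z)$. This multiplicity is $e_S(Z\cdot P)$, by additivity over the components of top dimension \cite[Theorem 14.7]{Ma}.

\emph{An upper bound.} We claim that every $Z$ of dimension $d$ satisfies
\begin{equation}\label{upper}
e_U(Z)\le\sigma^{d(d+1)/2}\deg Z.
\end{equation}
This is clear if $d=0$ or $o\notin Z$. Otherwise, let $S\le U$ be the largest integer such that $I_S$ contains a polynomial $P$ of bidegree $\le(H,D)$ not vanishing identically on $Z$. Such an $S\ge1$ exists, since $I_1$ is generated in bidegree $\le(1,1)$.

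If $S<U$, the polynomial provided by (\ref{chain}) lies in $I_{S+1}$, so it vanishes on $Z$. By (\ref{ideals}) it follows that
$$I_S^\sigma\OO_{Z,o}\subset I_U\OO_{Z,o}.$$
This inclusion is trivially true if $S=U$. In both cases (\ref{cut}) gives
$$e_U(Z)\le\sigma^de_S(Z)\le\sigma^de_S(Z\cdot P)\le\sigma^de_U(Z\cdot P).$$
Since $\deg(Z\cdot P)\le\deg Z$ by (\ref{bezout}), the claim follows by induction on $d$.

\emph{A lower bound.} We claim that
\begin{equation}\label{lower}
U\ll e_U(W).
\end{equation}
The ideal $I_U$ is generated by the $r$ elements $z^U$ and $X_i-y_i$, where $y_i\in k'[z]$ is congruent to $x_i/x_1$ modulo $z^U$. So $e_U(\Aff^r)$ equals its colength $U$. A subvariety of dimension $>n+1$ is not contained in $W$, and can be cut by an element of $\ker\phi$. Start from $\Aff^r$ and repeat this on every component. By (\ref{cut}) we obtain an effective cycle $\sum m_iZ_i$ of dimension $n+1$, independent of $U$, such that $\sum m_ie_U(Z_i)\ge U$ for all $U$. If $Z_i\ne W$, some polynomial outside $\ker\phi$ vanishes on $Z_i$, and (\ref{ideals}) shows that $e_U(Z_i)$ is bounded independently of $U$. As $e_U(W)\ge1$, this proves (\ref{lower}).

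\emph{Conclusion.} Since $\alpha^2=0$ and $H\ge D$, we have $\deg W\ll HD^n$. The first assertion follows from (\ref{upper}) and (\ref{lower}). In the second assertion, $Q$ lies in $I_U$ and does not vanish identically on $W$. Hence
$$U\ll e_U(W)\le e_U(W\cdot Q)\ll\deg(W\cdot Q)\ll D^n(H'+D'H/D),$$
by (\ref{lower}), (\ref{cut}), (\ref{upper}) and (\ref{bezout}). \CVD

\subsection{The estimate for generic $t$.}

From now on we write $n_0=n(\ff)$.

\begin{Proposition}\label{generic}
Let $N\ge D\ge1$ be integers, and let $P\in k(t)[z][X]$ be a form of degree $D$ with $\deg_zP\le N$ and $P(\ff)\ne0$. Then $v(P(\ff))\ll ND^{n_0}$.
\end{Proposition}

\Proof Put $\nu_0=v(P(\ff))$. We may suppose $\nu_0\ge D$. Choose $a$ such that $B=z^a\adj(\Phi)$ has entries in $k[t,z]$. Then $B\ff=\lambda\ff^{(1)}$ with $\lambda=z^a\delta/\rho$, and $v(\lambda)\ge0$ because $\min_iv(\ff_i)=0$. Define forms of degree $D$ by $P_0=P$ and $P_{i+1}(X)=P_i^{(1)}(BX)$. We have $P_{i+1}(\ff)=\lambda^DP_i(\ff)^{(1)}$. So the numbers $\nu_i=v(P_i(\ff))$ satisfy
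$$q\nu_i\le\nu_{i+1}\le\sigma\nu_i,\qquad\sigma=q+v(\lambda).$$
Moreover $\deg_zP_{i+1}\le q\deg_zP_i+O(D)$, whence $\deg_zP_i\le c_1q^iN$ for some integer $c_1\ge1$.

Take $i$ so large that $H=c_1q^iN\ge\nu_0$, and put $U=\nu_i$. For $S<\nu_0$, condition (\ref{chain}) is met by $z^{S+1}$. For $\nu_0\le S<U$, it is met by the first $P_j$ with $\nu_j>S$. Proposition~\ref{criterion}, applied with $k'=k(t)$ and $x=\ff$, gives $q^i\nu_0\le U\ll q^iND^{n_0}$. \CVD

\section{Proof of Theorem~\ref{main}}\label{theproof}

\subsection{Hyperderivatives.}

We define a subfield $k_0$ of $k$, and a ring homomorphism
$$\DD=\sum_{j\ge0}\eps^j\partial_j:\ k_0(t)((z))\longrightarrow k_0(t)((z))[[\eps]]$$
such that $\partial_0$ is the identity and $\DD(t)=t$.

In the arithmetic case we take $k_0=k$, and we let $\DD$ be the substitution $z\mapsto(1+\eps)z$. Thus $[\partial_jF]_m=\binom mj[F]_m$.

In the geometric case we choose $k_0$ finitely generated over $\FF_q$, containing $\theta$, and such that $\rho$, $\Phi$ and $\ff$ are defined over $k_0$. This is possible because, for large $m$, (\ref{recursion}) expresses $[\ff]_m$ in terms of earlier coefficients. As $\theta$ is transcendental over $\FF_q$, we can write $\theta=\vartheta^{p^a}$ with $a\ge0$ and $\vartheta\in k_0\setminus k_0^p$. Then $\vartheta$ belongs to a separating transcendence basis of $k_0$ over $\FF_q$. Send $\vartheta$ to $\vartheta+\eps$ and fix the other elements of this basis. By Hensel's lemma this extends to a homomorphism $\DD:k_0\to k_0[[\eps]]$ congruent to the identity modulo $\eps$. We extend it to $k_0(t)$ by fixing $t$, and to series in $z$ coefficient by coefficient. Note that $\DD(\theta)=\theta+\eps^{p^a}$.

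In both cases the operators $\partial_j$ preserve the ring $\RR_0=\RR\cap k_0(t)((z))$. They also preserve $k_0[t,z^{\pm1}]$ and do not increase sizes. Since $F^{(s)}$ lies in $k_0^{q^s}(t)((z^{q^s}))$, we have
\begin{equation}\label{constant}
\DD(F^{(s)})\equiv F^{(s)}\pmod{\eps^{q^s}}.
\end{equation}

The first lemma recovers the valuation of a series, after specialisation, from a hyperderivative of small order.

\begin{Lemma}\label{extraction}
Let $F\in\RR_0$ be non-zero, and put $\nu=v(F)$. Let $T\ge1$ be such that
$$\hgt([F]_{\nu+i})\le T+\frac{i}{4c_0}\qquad\text{for all }i\ge0.$$
There is an integer $j\ge0$ with $j\ll T$ such that $(\partial_jF)(\theta)\ne0$ and $|v((\partial_jF)(\theta))-\nu|\ll T$.
\end{Lemma}

\Proof In the geometric case write $[F]_\nu=(t-\theta)^eb$, where $b$ has neither a zero nor a pole at $\theta$. We have $0\le e\le T$, and
$$\DD([F]_\nu)|_{t=\theta}=(-\eps^{p^a})^e\bigl(b(\theta)+O(\eps)\bigr).$$
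So $j=p^ae$ gives $v((\partial_jF)(\theta))=\nu$.

In the arithmetic case put $x_i=[F]_{\nu+i}(\theta)z^{\nu+i}$, so that
$$(\partial_jF)(\theta)=\sum_{i\ge0}\binom{\nu+i}{j}x_i.$$
Applying (\ref{liouville}) to numerators and denominators, we get
$$v(x_0)\le\nu+2c_0T,\qquad v(x_i)\ge\nu-2c_0T+i/2.$$
In particular every $(\partial_jF)(\theta)$ has valuation at least $\nu-2c_0T$. Let $J=\lceil8c_0T\rceil$, so that $v(x_i)>\nu+2c_0T$ for $i>J$. By Vandermonde's identity, the matrix $\bigl(\binom{\nu+i}{j}\bigr)_{0\le i,j\le J}$ is a product of two unipotent triangular matrices, so it is invertible over $\FF_p$. Hence, for some $j\le J$, the sum $\sum_{i\le J}\binom{\nu+i}jx_i$ has valuation at most $v(x_0)$. The terms with $i>J$ do not change this valuation. \CVD

The second lemma bounds the cost of differentiating. What matters is that the bound does not involve $D$.

\begin{Lemma}\label{derivatives}
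Let $D,N,J\ge1$ be integers, let $P\in k_0[t,z][X]$ be a form of degree $D$ and size $\le N$, and put $F=P(\ff)$. For $0\le j\le J$ there are a form $R\in k[z][X]$ of degree $D$ and an element $\eta\in L^\times$ such that
$$R(\omega)=\eta\,(\partial_jF)(\theta),\qquad \max\{\deg_zR,|v(\eta)|\}\ll N+J\Log^{\kappa-1}J.$$
\end{Lemma}

\Proof Put $\Phi_s=\Phi\Phi^{(1)}\cdots\Phi^{(s-1)}$ and define $\rho_s$ in the same way, so that $\rho_s\ff=\Phi_s\ff^{(s)}$. Fix $s$ with $q^s>J$. By (\ref{constant}),
\begin{equation}\label{connection}
\DD(\ff)\equiv\mu\,G\ff\pmod{\eps^{J+1}},\qquad \mu=\frac{\rho_s}{\DD(\rho_s)},\qquad G=\DD(\Phi_s)\Phi_s^{-1}.
\end{equation}
In the arithmetic case $\mu=1$. In the geometric case the coefficients of $\mu$ lie in $k(t)$ and are regular at $\theta$. In both cases their values at $\theta$ lie in $k$.

Write $G=\sum G_i\eps^i$, so that $G_0=1$. Let $1\le i\le J$, and define $e\le s$ by $q^{e-1}\le i<q^e$. The matrix $\Phi_s$ is the product of $\Phi_e$ and an $e$-th twist. So (\ref{constant}) gives $G\equiv\DD(\Phi_e)\Phi_e^{-1}$ modulo $\eps^{q^e}$, and
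\begin{equation}\label{Gi}
G_i=\frac{\partial_i(\Phi_e)\adj(\Phi_e)}{\Pi_i},\qquad \Pi_i=\det\Phi_e=\prod_{b\ge0,\ q^b\le i}\delta^{(b)}.
\end{equation}
The numerator and the denominator both have size $\ll q^e\ll i$. We put $\Pi_0=1$.

If $i_1+\cdots+i_D\le J$, at most $J/q^b$ of these indices are $\ge q^b$. Thus $\Pi_{i_1}\cdots\Pi_{i_D}$ is a subproduct of
$$\Pi=\prod_{b\ge0,\ q^b\le J}(\delta^{(b)})^{\lfloor J/q^b\rfloor}.$$
This product and all its subproducts have size $\ll J\Log J$. When $\kappa=1$ we choose $\Pi$ differently. We have $\delta=\delta_1\delta_2$ with $\delta_1\in k[t]$ and $\delta_2\in k[z^{\pm1}]$. Since $\delta_2^{(b)}=\delta_2^{q^b}$, the exponent of $\delta_2$ in $\Pi_i$ is at most $2i$. So we may take
$$\Pi=\delta_2^{2J}\prod_{b\ge0,\ q^b\le J}(\delta_1^{(b)})^{\lfloor J/q^b\rfloor},$$
whose subproducts have size $\ll J$. In either case $\Pi(\theta)\ne0$, by (\ref{system}).

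Let $\DD P$ be obtained by applying $\DD$ to the coefficients of $P$, and define forms $P_i$ by
$$\Pi\cdot(\DD P)(GX)\equiv\sum_{i=0}^JP_i(X)\,\eps^i\pmod{\eps^{J+1}}.$$
Each coefficient of $P_i$ is a sum of products of $\Pi$, a hyperderivative of a coefficient of $P$, and entries of $G_{i_1},\ldots,G_{i_D}$ with $i_1+\cdots+i_D\le J$. By (\ref{Gi}) and the choice of $\Pi$, it lies in $k[t,z^{\pm1}]$ and has size $\ll N+J\Log^{\kappa-1}J$.

By (\ref{connection}) we have $\Pi\,\DD(F)\equiv\mu^D\sum_iP_i(\ff)\eps^i$ modulo $\eps^{J+1}$. Compare the coefficients of $\eps^j$ and set $t=\theta$. We obtain $\Pi(\theta)(\partial_jF)(\theta)=Q_\theta(\omega)$, where $Q$ is a $k$-linear combination of $P_0,\ldots,P_j$. Lemma~\ref{eliminate} and (\ref{liouville}) finish the proof. \CVD

\subsection{The auxiliary forms.}

\begin{Proposition}\label{auxiliary}
There is an integer $c_2\ge1$ such that, for all integers $D\ge1$ and $N\ge D\Log^\kappa D$, some form $R\in k[z][X]$ of degree $D$ satisfies
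$$\deg_zR\le c_2N,\qquad ND^{n_0}\le v_\omega(R)\le c_2ND^{n_0}.$$
\end{Proposition}

\Proof Write $N=yD\Log^\kappa D$ with $y\ge1$. Then $\Log N\ll\Log y\,\Log D$, so
\begin{equation}\label{logs}
D\Log^\kappa N\ll N.
\end{equation}
Put $M=ND^{n_0}$; we have $\Log M\ll\Log N$. Recall that the entries of $\ff$ lie in $k_0(t)[[z]]$, and apply Lemma~\ref{coefficients} over $k_0$. It provides an integer $T$, with $D\Log N\le T\ll D\Log N$, such that $d_M^D[F']_m$ is a polynomial of degree $\le T$ for all $m<M$ and all monomials $F'$ of degree $D$ in the entries of $\ff$.

Choose $n_0+1$ entries of $\ff$ which satisfy no non-trivial homogeneous relation over $k(t,z)$. We look for a form $P$ of degree $D$ in the corresponding variables, with coefficients in $k_0[t,z]$, such that
$$\deg_tP<T,\qquad \deg_zP<3\,n_0!\,N,\qquad v(P(\ff))\ge M.$$
The number of unknowns in $k_0$ is $3\,n_0!\,NT\binom{D+n_0}{n_0}\ge3TM$. Each $d_M^D[P(\ff)]_m$ with $0\le m<M$ is a polynomial of degree $<2T$, so there are at most $2TM$ linear conditions. A non-zero solution $P$ therefore exists, and $F=P(\ff)$ is non-zero. By Proposition~\ref{generic}, its valuation $\nu$ satisfies
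$$M\le\nu\ll M.$$

By Lemma~\ref{coefficients} again, there is $c_3\ge1$ such that, for all $i\ge0$,
$$\hgt([F]_{\nu+i})\le T+c_3D\Log(\nu+i+1)\le O(T)+c_3D\log(1+i).$$
For $\Lambda\ge1$ we have $\log(1+i)\le\log\Lambda+i/\Lambda$. With $\Lambda=4c_0c_3D$ this yields $\hgt([F]_{\nu+i})\le O(T)+i/(4c_0)$. Lemma~\ref{extraction} now provides $j\ll T$ such that $v((\partial_jF)(\theta))=\nu+O(T)$.

By (\ref{logs}) we have $T\Log^{\kappa-1}T\ll N$; in particular $\size(P)\ll N$. So Lemma~\ref{derivatives} gives a form $R$ of degree $D$ with $\deg_zR\ll N$ and $v_\omega(R)=\nu+O(N)$. Multiplying $R$ by a power of $z$ with exponent $O(N)$, we arrange that $v_\omega(R)\ge M$. \CVD

\subsection{End of the proof.}

Let $D_1\ge1$ and $N_1\ge D_1\Log^\kappa D_1$ be integers. We check the hypothesis of Proposition~\ref{criterion} for $k'=k$ and $x=\omega$, with bidegree $(c_2N_1,D_1)$ and
$$U=N_1D_1^{n_0},\qquad\sigma=2^{n_0+1}c_2.$$
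For $S<N_1$ we take $z^{S+1}$. For $N_1\le S<U$, let $d$ be the least positive integer such that $N_1d^{n_0}>S$. Then $2\le d\le D_1$ and $N_1d^{n_0}\le2^{n_0}S$. So the form given by Proposition~\ref{auxiliary} for $d$ and $N_1$ satisfies (\ref{chain}).

Put $n=n(\omega)$. The first assertion of Proposition~\ref{criterion} gives $D_1^{n_0}\ll D_1^n$ for all $D_1$, hence $n_0\le n$. Conversely, a non-trivial homogeneous relation over $L[t]$ between some entries of $\ff$ can be divided by the largest possible power of $t-\theta$. It then specialises to a non-trivial relation over $L$ between the same entries of $\omega$. Hence $n=n_0$.

Now let $Q$ be as in Theorem~\ref{main}. Lemma~\ref{eliminate} gives a form $R\in k[z][X]$ of degree $D$ with $\deg_zR\ll N$ and $v_\omega(R)=v(Q_\theta(\omega))+O(N+D)$. For an integer $\lambda\ge1$ we choose
$$D_1=\lambda D,\qquad N_1=\lambda N+\lceil D_1\Log^\kappa D_1\rceil.$$
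If $v_\omega(R)\ge U$, the second assertion of Proposition~\ref{criterion} gives
$$N_1D_1^n\ll D_1^n(N+DN_1/D_1)\le\frac2\lambda N_1D_1^n,$$
with a constant independent of $\lambda$. This is false once $\lambda$ is a sufficiently large constant. For such a $\lambda$ we conclude that
$$v_\omega(R)<N_1D_1^n\ll D^n(N+D\Log^\kappa D),$$
and Theorem~\ref{main} follows. \CVD

\section{Periods, families and quasi-modular forms}\label{applications}

\subsection{Proof of Theorem~\ref{periods}.}

Let $\psi$ be as in (\ref{motive}), with $\xi_1,\ldots,\xi_m\in\Kb(\psi(\theta))$. Every $x\in\Kb^\times$ satisfies $x=x^{1-q}x^{(1)}$, so we may append finitely many such constants to $\psi$. We may therefore suppose that one entry of $\psi$ is $1$ and that the $\xi_i$ lie in $K(\omega)$, where $\omega=\psi(\theta)$. We can then write $\xi_i=p_i(\omega)/p_0(\omega)$, with forms $p_0,\ldots,p_m\in A[X]$ of the same degree $e\ge1$.

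By \cite[Proposition 3.1.3]{ABP}, the entries of $\psi$ are entire, and their Taylor coefficients lie in $\Kb$ and generate a finite extension of $K_\infty$. So there is a finite extension $L\subset\Kb$ of $K$ which contains the coefficients of $\Phi$, and whose closure in $C$ contains those of $\psi$. This closure is a local field $k((z))$, with $k$ finite and $z\in L$. After adjoining $k$, the field $L$ is a finite extension of $k(z)$.

Expanding the Taylor coefficients in powers of $z$, we regard $\psi$ as an element of $k[t]((z))^r$. The two definitions of the twist agree. So do the two definitions of $\psi(\theta)$: since $\psi$ is entire, the double series in $t$ and $z$ is summable at $t=\theta$. The vector $\psi$ is admissible with $\rho=1$, because $\theta\ne\theta^{q^{i+1}}$ for $i\ge0$, and $n(\omega)=n$.

Let $Q$ be obtained from $p_0^DP(p_1/p_0,\ldots,p_m/p_0)$ by writing $t$ in place of $\theta$. It is a form of degree $eD$ and size $\ll N+D$, and
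$$Q_\theta(\omega)=p_0(\omega)^DP(\xi_1,\ldots,\xi_m).$$
On $k((z))^\times$, the function $-\log|\cdot|$ is a positive multiple of $v$. Theorem~\ref{main} thus gives the required inequality. \CVD

\subsection{Proof of Theorem~\ref{multiplicity}.}

Take $k=C$, and let $L\subset C((z))$ be the function field of the curve. The map $Z\mapsto\Phi Z^{(1)}\Phi_0^{-1}$ preserves $1+z\Mat_r(C(t)[[z]])$ and multiplies the valuations of differences by at least $q$. It therefore has a unique fixed point $\bfy$, as stated in (\ref{family}). Iterating from the identity matrix shows that the coefficients of $\bfy$ have their finite poles among the $\theta^{q^i}$, $i\ge1$.

With $\rho=\det\Phi_0$ we have $\rho\bfy=\Phi\bfy^{(1)}\adj(\Phi_0)$. Let $\ff$ consist of $1$ and the entries of $\bfy$. It satisfies a system (\ref{system}) whose determinant is an element of $L^\times$ times a power of $t-\theta^q$. So $\ff$ is admissible with $\kappa=1$, and we apply Theorem~\ref{main} to the homogenisation of $P$ in degree $D$. \CVD

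\subsection{Proof of the corollaries.}

We use Pellarin's deformations $\bfh$ and $\bfe$ of $h$ and $E$. The following facts are in \cite[\S~2.3.2, Propositions 2.11 and 2.12]{BP}. At each point of $\Omega$, the functions $\bfh$ and $\bfe$ are entire in $t$, and their values at $t=\theta$ are $h$ and $E$. They have expansions in $\FF_q[t,\theta][[u]]$, where $u$ is the parameter at infinity. They satisfy
$$\bfh^{(1)}=-h^{q-1}\bfe,\qquad (t-\theta^q)\bfe^{(1)}=g\bfe+\bfh.$$
For a non-zero $\gamma$ independent of $t$, put $a=g/\gamma^{q-1}$ and $b=(h/\gamma^{q+1})^{q-1}$. These relations become
\begin{equation}\label{ranktwo}
\ff=\begin{pmatrix}a/b& t-\theta^q\\ -1/b&0\end{pmatrix}\ff^{(1)},\qquad\ff=\begin{pmatrix}\bfh/\gamma^q\\ \bfe/\gamma\end{pmatrix}.
\end{equation}

\noindent\emph{Proof of Corollary~\ref{examples}.} A compositum of finitely many fields of periods is a field of periods, by taking block diagonal matrices. The field $\Kb(\tilde\pi)$ is one by \cite[\S~3.1.2]{ABP}, and $\Kb(\tilde\pi^s,\zeta(s))$ is one by Anderson and Thakur \cite{AT}. This proves the first point.

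For the second, evaluate (\ref{ranktwo}) at $z_0$, with $\gamma^{q+1}=h(z_0)\ne0$. Then $b=1$ and $a^{q+1}=-j(z_0)\in\Kb$, so the system is of the form (\ref{motive}). Its field of periods is $\Kb(\gamma,E(z_0))$. This field has transcendence degree at most $2$ and contains the three values. \CVD

\noindent\emph{Proof of Corollary~\ref{quasi}.} We have $g=1+\cdots$ and $h=-u+\cdots$. Let $\gamma\in1+uC[[u]]$ satisfy $\gamma^{q-1}=g$, and put $z=h/\gamma^{q+1}$. Then $C[[u]]=C[[z]]$ and $v=\nu_\infty$. In (\ref{ranktwo}) we now have $a=1$ and $b=z^{q-1}$. So $\ff$ is admissible for $k=C$ and $L=C(z)$, with $\kappa=1$. Its value is $\omega=(z\gamma,E/\gamma)$, and $n(\omega)\le1$.

The form $f$ is an isobaric polynomial of weight $w$ in $g,h,E$, of degree $l$ in $E$, the weights being $q-1$, $q+1$ and $2$. Since $E/\gamma^2=z\omega_2/\omega_1$, we can write $\omega_1^lf=\gamma^wQ(\omega)$, where $Q\in C[z][X_1,X_2]$ is a form of degree $l$ with $\deg_zQ\le w$. Theorem~\ref{main} gives $\nu_\infty(f)\ll l(w+l\Log l)$. The corollary follows, because $w\ge2l$. \CVD

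\section{Final remarks}

\begin{Remark}\label{sharp}
{\em Let $n\ge1$, and let $\xi=(\xi_1,\ldots,\xi_n)$ be a transcendence basis of a field of periods. As above, the $\xi_i$ lie in a field $k((z))$ with $k$ finite. The polynomials $P$ of Theorem~\ref{periods} form an $\FF_q$-vector space of dimension at least $ND^n/n!$, and they satisfy $v(P(\xi))\ge-O(N+D)$. Cancelling as many coefficients as possible, we find $P\ne0$ with
$$\log|P(\xi)|\le-c'ND^n+O(N+D),$$
for some constant $c'>0$. Similarly, in Theorem~\ref{multiplicity} there is a polynomial with $ND^n/n!\le\ord P(z,Y)<\infty$. Hence both theorems are sharp, up to the value of $c$, when $D$ is large and $N\ge D\Log^2D$.}
\end{Remark}

\begin{Remark}
{\em Theorem~\ref{main} applies to finite places too. Let $L$ be a finite extension of $K$, let $k((z))$ be its completion at a finite place, with $k(z)\subset L$, and let $\theta_0\in k$ be the residue of $\theta$. Let $s\ge1$, and let $\alpha_1,\ldots,\alpha_m\in L$ have positive valuation. With $\rho=(t-\theta_0^q)^s$, consider the system
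$$\rho\ff_0=(t-\theta^q)^s\ff_0^{(1)},\qquad \rho\ff_i=(t-\theta^q)^s\alpha_i\ff_0^{(1)}+\ff_i^{(1)}\quad(1\le i\le m).$$
Iteration from $(1,\alpha_1,\ldots,\alpha_m)$ converges to an admissible solution $\ff$. The $e$-th iterate is congruent to $\ff$ modulo $z^{q^e}$, and its coefficients have height $O(e)$. So its value at $\theta$ tends to $\omega=\ff(\theta)$. Computing the iterates, we find
$$\omega_0=\prod_{e\ge1}\Bigl(\frac{\theta-\theta^{q^e}}{\theta-\theta_0^{q^e}}\Bigr)^s\ne0,\qquad
\frac{\omega_i}{\omega_0}=\sum_{e\ge0}\frac{\alpha_i^{q^e}}{\bigl((\theta-\theta^q)\cdots(\theta-\theta^{q^e})\bigr)^s}.$$
Thus the inequality of Theorem~\ref{periods} holds for these $v$-adic Carlitz polylogarithms, with the $v$-adic absolute value and with $n$ their transcendence degree.}
\end{Remark}

\begin{Remark}
{\em The method has two limits. First, it does not remove the logarithms. One comes from the degrees in Lemma~\ref{coefficients}, and the other from the denominator $\Pi$, which behaves like a Carlitz factorial. Second, the exponent $n$ in Theorem~\ref{periods} is the transcendence degree of a field of periods containing the $\xi_i$. We do not know whether it can be replaced, uniformly in $D$ and $N$, by the transcendence degree of $K(\xi_1,\ldots,\xi_m)$.}
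\end{Remark}

\end{document}
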